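# Fooling polytopes with polylogarithmic seed length in Gaussian space and the solid cube

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an explicit pseudorandom generator that fools intersections of $m$ halfspaces in $n$-dimensional Gaussian space with error $\delta$ and seed length $O(\log n)+\operatorname{polylog}(m/\delta)$. For the solid cube, and for every log-concave product measure, we obtain seed length $\operatorname{polylog}(nm/\delta)$. Earlier seed lengths were polynomial in $m$ or in $1/\delta$. We use the Gaussian smoothing method of Fang and Koike, and extend their derivative estimate from rectangles to arbitrary polytopes, at every order.

## 1. Introduction

An *$m$-polytope* is a possibly unbounded set
$$K=\{x\in\mathbb R^n:\langle a_j,x\rangle\le b_j,\ j=1,\dots,m\}.$$
A random vector $X$ *$\delta$-fools* $m$-polytopes under a measure $\mu$ if $|P(X\in K)-\mu(K)|\le\delta$ for every such $K$. An *explicit generator with seed length $s$* computes $X$ from $s$ random bits in time $\operatorname{poly}(n,s)$.

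A random point set achieves $s=O(\log(nm/\delta))$. The problem is to come within a polynomial of this explicitly. The best previous results are as follows.

| Source | Measure | Seed length |
|---|---|---|
| Gopalan, O'Donnell, Wu, Zuckerman [GOWZ] | many product measures | $O((m\log(m/\delta)+\log n)\log(m/\delta))$ |
| Harsha, Klivans, Meka [HKM] | Gaussian | $\operatorname{poly}(\log m,1/\delta)\log n$ |
| Chattopadhyay, De, Servedio [CDS] | Gaussian | $O(\log n)+\operatorname{poly}(\log m,1/\delta)$ |
| O'Donnell, Servedio, Tan [OST] | Boolean cube (comparable for the solid cube) | $\operatorname{poly}(\log m,1/\delta)\log n$ |

See [QYZZ] for a recent account. For $m=n$ and $\delta=1/n$, all these bounds are polynomial in $n$. To our knowledge, no generator polylogarithmic in both $m$ and $1/\delta$ was known for any of these measures.

Throughout, $m\ge3$, $0<\delta\le1/3$ and $L=\log m$. We write $\gamma$ for standard Gaussian measure, $\varphi$ for its density, and $g$ for a vector with law $\gamma$. The letter $C$ denotes absolute constants.

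**Theorem 1.** There is an explicit generator that $\delta$-fools $m$-polytopes under $\gamma$ with seed length
$$O\big(\log n+L^{12}\log^4(L/\delta)\big).$$

Call a product measure *$\alpha$-regular* if each marginal has a density that is supported in $[-1,1]$, is at most $1/\alpha$, and is at least $\alpha$ on some interval of length $\alpha$.

**Theorem 2.** Let $\mu$ be $\alpha$-regular. Given access to its marginal quantile functions, there is an explicit generator that $\delta$-fools $m$-polytopes under $\mu$ with seed length $\operatorname{poly}(\log(nm/\delta)/\alpha)$.

The solid cube $[-1,1]^n$ has $\alpha=1/2$. A log-concave product measure is covered with $1/\alpha=O(\log(n/\delta))$: truncate each coordinate at $C\log(n/\delta)$ standard deviations and rescale.

Enumerating seeds gives deterministic algorithms with $2^{\operatorname{polylog}(nm/\delta)}$ arithmetic operations. They approximate, to additive error $\delta$, any multivariate normal distribution function and the volume of $K\cap[0,1]^n$.

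### The method

The arguments in [HKM, OST] smooth the indicator of $K$ by adding independent noise to each constraint. This changes the probability being computed, so the noise must have size at most about $\delta$. That costs $\operatorname{poly}(1/\delta)$.

Fang and Koike [FK] instead smooth with a part of the target Gaussian itself. They bound the $r$-th derivatives of the smoothed indicator of a rectangle by $C_rL^{r/2}$, building on Anderson, Hall and Titterington. Their argument needs a non-singular covariance, which here means linearly independent normals.

Fang, Koike, Liu and Zhao [FKLZ] used the divergence theorem to treat polytopes for $r\le3$, with angle conditions at order three. Central limit theorems with nearly optimal rates and unrestricted covariance are now known [CCKK26, LM]. Their errors are polynomial in the number of summands, whereas we need much smaller errors and hence derivatives of unbounded order.

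For $S\subset[m]$, let $V_S=\operatorname{span}\{a_j:j\in S\}$ and let $P_S$ be the orthogonal projection onto $V_S$. Put
$$\|y\|_{(q)}=\max_{|S|\le q}|P_Sy|.$$

**Theorem 3.** Let $K$ be any $m$-polytope and $u(x)=P(x+g\in K)$. For all integers $r\ge1$ and all $x,y\in\mathbb R^n$,
$$|\partial_y^ru(x)|\le\big(CrL^4\,\|y\|_{(3rL)}\big)^r .$$

All three theorems rest on a boundary estimate that is *relative* to $\gamma(K)$, which allows it to be iterated. They do not cover the discrete cube $\{0,1\}^n$, where the problem remains open.

## 2. A relative boundary estimate

We always delete constraints with zero normal, since they are vacuous or make $K$ empty. Write $s_j(x)=b_j-\langle a_j,x\rangle$ for the *slack* of constraint $j$.

In this section $\gamma(K)>0$ and $k=\log(e/\gamma(K))$. Let $c$ be the barycenter of $\gamma(\cdot\mid K)$, and put $\bar s_j=s_j(c)>0$. Define
$$K_t=c+t(K-c)=\{x:s_j(x)\ge(1-t)\bar s_j\text{ for all }j\}.$$

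The *greedy process* starts with $S=\emptyset$. While some $j$ satisfies $\operatorname{dist}(a_j,V_S)>3\bar s_j$, it adds such a $j$ to $S$.

**Lemma 4.** Suppose the process has chosen $j_1,\dots,j_p$, at successive distances $d_1,\dots,d_p$. Then
$$\gamma(K)\le\prod_{i=1}^p\frac{e\,\bar s_{j_i}}{\sqrt{2\pi}\,d_i},\tag{1}$$
and each factor is less than $1/e$. Hence the process stops with $|S|\le k$ and $\operatorname{dist}(a_j,V_S)\le3\bar s_j$ for every $j$.

*Proof.* The Gaussian vector $(s_{j_i}(g))_{i\le p}$ has density at most $\prod_i(\sqrt{2\pi}d_i)^{-1}$. Its coordinates are nonnegative when $g\in K$. Therefore
$$\int_K\exp\Big(-\sum_i s_{j_i}(x)/\bar s_{j_i}\Big)d\gamma\le\prod_i\frac{\bar s_{j_i}}{\sqrt{2\pi}\,d_i}.$$
By Jensen's inequality the left side is at least $e^{-p}\gamma(K)$. Finally, $e/(3\sqrt{2\pi})<1/e$. ∎

**Proposition 5.** For $0\le\eta\le1/(52L)$,
$$\gamma(K_{1-\eta})\ge e^{-CkL^3\eta}\,\gamma(K).$$

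*Proof.* Talagrand's inequality [T] couples $g$ with $X\sim\gamma(\cdot\mid K)$ so that $E|g-X|^2\le2\log(1/\gamma(K))$. Thus
$$|c|^2\le2k,\qquad E\operatorname{dist}(g,K)^2\le2k.\tag{2}$$

Put $\varepsilon=1/(26L)$. Let $\Pi$ be the nearest-point map onto $K_{1-\varepsilon}$, and let $v(x)=x-\Pi x$. Let $N(x)$ be the codimension of the face whose relative interior contains $\Pi x$. Then $v(x)\in V_S$ for some $S$ with $|S|=N(x)$. Write $v=v(g)$, $N=N(g)$ and $R=E|v|^2$.

*Step 1: $v$ is spanned by few normals.* The points assigned to a given face form a convex set, on which $\Pi$ is the orthogonal projection onto that face's affine hull. So the Lipschitz map $v(\cdot)$ has divergence $N(\cdot)$ almost everywhere. Gaussian integration by parts gives the degrees-of-freedom identity of [MW]:
$$EN=E\langle v,g\rangle .$$

Let $Y=\max_S(|P_Sg|^2-12L|S|)\ge0$. Since $Ee^{|P_Sg|^2/4}\le2^{|S|/2}$,
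$$Ee^{Y/4}\le\sum_{i\ge0}(\sqrt2\,m^{-2})^i\le1.2,$$
and so $EY\le1$. Now $\langle v,g\rangle\le|v|\sqrt{12LN+Y}$. Cauchy–Schwarz gives $(EN)^2\le R(12L\,EN+1)$, whence
$$EN\le13LR+1.\tag{3}$$

*Step 2: $v$ is short.* Let $x'$ be the point of $K$ nearest to $g$. The point $z=c+(1-\varepsilon)(x'-c)$ lies in $K_{1-\varepsilon}$, so $\langle v,z-\Pi g\rangle\le0$. Hence
$$|v|^2\le\langle v,g-z\rangle=(1-\varepsilon)\langle v,g-x'\rangle+\varepsilon\langle v,g-c\rangle .$$
Taking expectations and using (2) and (3),
$$R\le\sqrt{2kR}+\varepsilon EN\le\sqrt{2kR}+R/2+1.$$
So $R\le Ck$ and $EN\le CkL$. By Markov's inequality, with probability at least $1/2$,
$$|v|\le R_0:=C\sqrt k,\qquad N\le N_0:=CkL.\tag{4}$$

*Step 3: covering the values of $v$.* Let $Q=\{h:|\langle a_j,h\rangle|\le\bar s_j\text{ for all }j\}$. Under $\gamma(\cdot\mid K)$, Markov's inequality gives $0\le s_j\le2m\bar s_j$ for all $j$ with probability at least $1/2$. Hence $\gamma(c+2mQ)\ge e^{-k}$.

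Let $\gamma_V$ be standard Gaussian measure on a subspace $V$. For a symmetric convex set $B$, symmetry and Prékopa's theorem give $\gamma(c+B)\le\gamma(B)\le\gamma_V(B\cap V)$. A change of variables also gives
$$\gamma_V\big(h+\lambda(B\cap V)\big)\ge e^{-|h|^2/2}\lambda^{\dim V}\gamma_V(B\cap V)\qquad(h\in V,\ 0<\lambda\le1).$$

Take $V=V_S$ with $|S|\le N_0$. Choose a maximal family of disjoint sets $h+\frac\varepsilon4(Q\cap V)$ with $h\in V$ and $|h|\le R_0$. By these inequalities it has at most $e^{R_0^2/2+k}(8m/\varepsilon)^{N_0}$ members. By maximality, the sets $h+\frac\varepsilon2Q$ cover the ball of radius $R_0$ in $V$. Taking all such $S$ produces at most $e^{CkL^2}$ centers $h$.

Since $K_{1-\varepsilon}+\frac\varepsilon2Q\subset K_{1-\varepsilon/2}$, on the event (4) we have $g\in h+K_{1-\varepsilon/2}$ for one of these centers. Some center therefore satisfies $\gamma(h+K_{1-\varepsilon/2})\ge e^{-CkL^2}$. Cauchy–Schwarz gives $\gamma(h+B)\le e^{|h|^2/2}\gamma(B)^{1/2}$ for every Borel set $B$. Thus
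$$\gamma(K_{1-\varepsilon/2})\ge e^{-CkL^2}.$$
The function $t\mapsto\log\gamma(K_t)$ is concave by Prékopa's theorem. Interpolating between $t=1-\varepsilon/2$ and $t=1$ proves the proposition. ∎

For a facet $G$ of $K$, let $\bar s_G$ be the distance from $c$ to its hyperplane. A change of variables and the divergence theorem give
$$\frac d{dt}\gamma(K_t)\Big|_{t=1}=\int_K\big(n-|x-c|^2\big)\,d\gamma=\sum_G\bar s_G\int_G\varphi .$$
With Proposition 5, this yields
$$\sum_G\bar s_G\int_G\varphi\le\min\{n,\ CkL^3\}\,\gamma(K).\tag{5}$$

## 3. Proof of Theorem 3

Translating $K$, we may take $x=0$. Projecting onto the span of the normals, we may assume $n\le m$. We may also assume $\gamma(K)>0$ and, by homogeneity, $\|y\|_{(3rL)}=1$. Put $\kappa=\lceil rL\rceil$, so that $r+\kappa\le3rL$.

For each nonempty face $F$, including $K$ itself, define
$$u_F(x)=\int_F\varphi(z-x)\,d\mathcal H^{\dim F}(z),\qquad w_F=u_F(0),\qquad \hat w_F=w_F+m^{-\operatorname{codim}F}.$$
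Write the affine hull of $F$ as $z_F+W_F$, where $W_F$ is a linear subspace and $z_F\perp W_F$. On this affine hull, $\varphi$ is the standard Gaussian density of $W_F$ multiplied by
$$\lambda_F=(2\pi)^{-\operatorname{codim}F/2}e^{-|z_F|^2/2}\le1 .$$
The face $F$ has at most $m$ facets $G$. Their outer unit normals $\nu_G\in W_F$ are normalized projections of some of the $a_j$.

**Step 1: removing thin directions.** We claim there is a subspace $E_F\subset W_F$, spanned by at most $\kappa$ of the $\nu_G$, such that
$$\sum_G\operatorname{dist}(\nu_G,E_F)\,w_G\le C\kappa L^3w_F+3me^{-\kappa}.\tag{6}$$

Since $\lambda_F\le1$, it suffices to prove this with all the weights divided by $\lambda_F$. So regard $F$ as a polytope in the Gaussian space $W_F$. Run the greedy process on its facets, taking a facet with the smallest $\bar s_G$ as the first choice if any choice is possible.

Suppose the process stops within $\kappa$ steps, and let $E_F$ be the resulting span. The left side of (6) is at most $3\sum_G\bar s_Gw_G$. By (5), this is at most $C\kappa L^3w_F$ if $w_F\ge e^{-\kappa}$, and at most $3me^{-\kappa}$ otherwise.

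Suppose instead that the process makes $\kappa+1$ steps. Then (1) gives $w_F\le2e^{-\kappa}\min_G\bar s_G$. Now (5) gives $\sum_Gw_G\le2me^{-\kappa}$, and we take $E_F=\{0\}$. This proves (6).

**Step 2: a recursion over faces.** Let $\operatorname{codim}F\le r-1$. Then $W_F^\perp\oplus E_F=V_S$ for some $S$ with $|S|\le r-1+\kappa$. Put $h_F=P_Sy$, so $|h_F|\le1$.

Since $y-h_F\in W_F$, the divergence theorem on $F$ gives the following identity between functions of $x$:
$$\partial_yu_F=\partial_{h_F}u_F-\sum_G\theta_{FG}\,u_G,\qquad\theta_{FG}=\langle\nu_G,y-h_F\rangle .\tag{7}$$

We have $\theta_{FG}=\langle\nu_G-P_S\nu_G,y\rangle$. The vector $\nu_G-P_S\nu_G$ has length $\operatorname{dist}(\nu_G,E_F)$ and lies in the span of at most $r+\kappa$ normals. Hence
$$|\theta_{FG}|\le\operatorname{dist}(\nu_G,E_F)\le1 .$$
Also $me^{-\kappa}\le m^{-\operatorname{codim}F}$. As $F$ has at most $m$ facets, (6) gives
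$$\sum_G|\theta_{FG}|\,\hat w_G\le B\,\hat w_F,\qquad B=C\kappa L^3.\tag{8}$$

**Step 3: derivatives in short directions.** Let $\operatorname{codim}F\le r$, $p\le r$, and $|h_1|,\dots,|h_p|\le1$. We claim that
$$|\partial_{h_1}\cdots\partial_{h_p}u_F(0)|\le A^p\,\hat w_F,\qquad A=C\sqrt\kappa.\tag{9}$$

Use the identity $\varphi(z-x)=\varphi(z)Ee^{\langle x,z+\mathrm ig\rangle}$. If $\xi$ is an independent standard Gaussian vector in $W_F$, the left side of (9) is at most
$$\lambda_F\,E\Big[1_F(z_F+\xi)\prod_{l=1}^p|\langle h_l,z_F+\xi+\mathrm ig\rangle|\Big].$$
Apply Hölder's inequality with exponent $2\kappa$ for each of the $p$ linear factors. This gives the bound
$$w_F^{\,1-p/(2\kappa)}\Big(\lambda_F^{1/(2\kappa)}\big(|z_F|+C\sqrt\kappa\big)\Big)^p .$$
The expression in the large parentheses is at most $C\sqrt\kappa$, because $\lambda_F\le e^{-|z_F|^2/2}$. The first factor is at most $e^{p/2}\hat w_F$, because $\hat w_F\ge e^{-\kappa}$. This proves (9).

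**Step 4: induction.** Whenever $\operatorname{codim}F+p+i\le r$ and all $|h_l|\le1$,
$$|\partial_y^i\partial_{h_1}\cdots\partial_{h_p}u_F(0)|\le(A+B)^iA^p\,\hat w_F .$$
For $i=0$ this is (9). For $i\ge1$, apply (7) to one of the derivatives $\partial_y$, and then use the induction hypothesis and (8). Taking $F=K$, $p=0$ and $i=r$ gives
$$|\partial_y^ru(0)|\le2(A+B)^r\le(CrL^4)^r.\qquad∎$$

## 4. Proof of Theorem 1

We use a geometrically weighted sum of Gaussian vectors with bounded independence, a form of generator due to Kane [K]. Normalize $|a_j|=1$. Fix a small absolute constant $c_0$, then a large one $C_0$, and set
$$r=\lceil C_0\log(L/\delta)\rceil,\qquad q=3rL,\qquad d=2\lceil qL\rceil,$$
$$\tau=\frac{c_0}{\sqrt r\,L^5},\qquad\rho=\sqrt{1-\tau^2},\qquad T=\lceil r/\tau^2\rceil .$$

**One step.** Let $Y$ be independent of $g$, with $d$-wise independent standard normal coordinates. Each $|P_SY|^d$ is a polynomial of degree $d$, so it has its Gaussian expectation. Hence
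$$E\|Y\|_{(q)}^d\le(m+1)^q(q+d)^{d/2},$$
and so $E\|Y\|_{(q)}^r\le(C\sqrt r\,L)^r$.

Let $u(x)=P(x+g\in K/\rho)$. By Theorem 3, $u(\tau Y/\rho)$ differs from its Taylor polynomial of degree $r-1$ at $0$ by at most $(C\tau L^4\|Y\|_{(q)})^r$. The expectation of that polynomial is unchanged if $Y$ is replaced by a true Gaussian vector, in which case $\tau Y+\rho g\sim\gamma$. Therefore, for every $m$-polytope $K$,
$$|P(\tau Y+\rho g\in K)-\gamma(K)|\le2(C\tau\sqrt r\,L^5)^r\le2^{-r}.\tag{10}$$

**Iteration.** Take independent copies $Y^{(i)}$ of $Y$, and put
$$X_t=\tau\sum_{i=0}^{t-1}\rho^iY^{(i)}+\rho^tg .$$
Condition on $Y^{(0)},\dots,Y^{(t-1)}$ and apply (10) to a translated and rescaled copy of $K$. This gives $|P(X_{t+1}\in K)-P(X_t\in K)|\le2^{-r}$. Thus $X_T$ fools $m$-polytopes with error $T2^{-r}\le\delta/2$.

**Discretization.** Let $b=\lceil C(r+\log n)\rceil$. Realize each copy of $Y$ as
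$$Y_l=\Phi^{-1}\big((\xi_l+\zeta_l)/2^b\big).$$
Here $\Phi$ is the normal distribution function, the $\xi_l$ are $d$-wise independent and uniform on $\{0,\dots,2^b-1\}$, and the $\zeta_l$ are independent and uniform on $(0,1)$. The $\xi_l$ cost $db$ random bits, using a random polynomial over $\mathbb F_{2^b}$.

Obtain $\tilde X$ from $X_T$ by deleting $\rho^Tg$ and replacing every $\zeta_l$ by $1/2$. Monotonicity of $\Phi^{-1}$ and the Gaussian tail bound show that each $Y_l$ changes by at most $C2^{-b/2}$ in mean. Hence
$$E\max_j|\langle a_j,X_T-\tilde X\rangle|\le e_0:=C\sqrt L\,e^{-r/2}+CTn2^{-b/2}.$$
Finite-precision evaluation can be absorbed in $e_0$.

Except with probability $\sqrt{e_0}$, this maximum is at most $\sqrt{e_0}$. Nazarov's inequality [FK, Lemma 2.1] says that shifting all the $b_j$ by $\eta$ changes $\gamma(K)$ by at most $|\eta|(\sqrt{2L}+2)$. Compare $K$ with the two polytopes obtained from the shifts $\pm\sqrt{e_0}$. This shows that $\tilde X$ has error at most $\delta/2+C\sqrt{Le_0}\le\delta$. Its seed length is
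$$Tdb=O\big(L^{12}r^3(r+\log n)\big).\tag{11}$$

**Reducing the dependence on $n$.** We follow [CDS] and use two published results.

* [KMN]: there is an explicit random $n'\times n$ matrix $\Theta$, with $n'=O(\Delta^{-2}\log(1/\beta))$, that preserves the squared length of any fixed vector to relative error $\Delta$ with probability $1-\beta$. Its seed length is $O(\log n+\log(1/\beta)\log(\log(1/\beta)/\Delta))$.
* [CCKK22, Proposition 2.1]: if two centered Gaussian vectors in $\mathbb R^m$ have covariances within $\Delta$ entrywise, and one has unit variances, then their distribution functions differ by at most $C\sqrt\Delta\,L$.

Take $\Delta=(\delta/L)^2$ and $\beta=\delta/(2m^2)$. Output $\Theta^\top\tilde X$, where $\tilde X$ is an independent copy of the generator above in dimension $n'$.

Given $\Theta$, the event $\Theta^\top\tilde X\in K$ says that $\tilde X$ lies in the polytope with normals $\Theta a_j$. By polarization, with probability $1-\delta$ their Gram matrix is entrywise within $\Delta$ of the original one. The total error is therefore $O(\delta)$. Since $\log n'=O(r)$, (11) gives total seed length $O(\log n+L^{12}r^4)$. Rescaling $\delta$ completes the proof. ∎

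## 5. Proof of Theorem 2

A regular product measure has a Gaussian component on a random set of coordinates. We use this component to show that a typical point is close to few independent constraints. We then apply the iterated restriction scheme of Ajtai and Wigderson [AW], treating large coefficients by CNF formulas as in [OST].

### 5.1. A Gaussian point is close to few independent constraints

**Lemma 6.** Let $0<\beta\le1/3$. There are $q\le CL\log(1/\beta)$ and $\varepsilon=1/(CqL^3)$ with the following property. For any $m$-polytope $K$, every $x\in K$ outside a set of Gaussian measure at most $\beta$ admits a set $S$ with $|S|\le q$ and
$$s_j(x)\ge\varepsilon\operatorname{dist}(a_j,V_S)\quad\text{for all }j.\tag{12}$$

*Proof.* Call $\{x:b_j'\le\langle a_j,x\rangle\le b_j''\text{ for all }j\}$ a *cell* if $b_j''\le b_j$ for all $j$. We allow $b_j'=-\infty$. Put
$$R=\lceil\log_2(2/\beta)\rceil,\qquad\theta=\tfrac12\beta(2m)^{-R},\qquad q=\log(e/\theta).$$

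Let $B$ be a cell with $\gamma(B)\ge\theta$. It has at most $2m$ constraints. By Proposition 5, $\gamma(B_{1-3\varepsilon})\ge\gamma(B)/2$. By Lemma 4 applied to $B$, every point of $B_{1-3\varepsilon}$ satisfies (12). Up to null sets, the rest of $B$ splits into at most $2m$ cells, according to the first violated constraint of $B_{1-3\varepsilon}$.

Start with $K$ and repeat this for $R$ rounds, discarding cells of measure less than $\theta$. The discarded measure is at most $(2m)^R\theta=\beta/2$. The measure still untreated is at most $2^{-R}\le\beta/2$. ∎

### 5.2. Transfer to the product measure

First we make the normals integral. For a unit normal, $\langle a_j,x\rangle$ has density at most $\sqrt n/\alpha$ under $\mu$. Take $M=\lceil Cmn^2/(\alpha\delta)\rceil$. Round the unit normals to multiples of $1/M$ and shift the thresholds by $\pm n/M$. On $[-1,1]^n$, this sandwiches $K$ between two polytopes whose measures differ by at most $\delta/4$.

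It therefore suffices to fool, with error $\delta/2$, the *integral* $m$-polytopes: those whose normals have integer entries bounded by $M$. Their thresholds remain arbitrary.

Let $\beta$ be small, to be chosen at the end. Below, "poly" means $(\log(nmM/\beta)/\alpha)^{O(1)}$. All bounds remain valid, with the same parameters, when there are fewer than $n$ variables.

Put $\zeta=\alpha\beta/m$, and let $N$ be the least power of two exceeding $6nM/(\beta\zeta)$. For $\xi\in[N]$, let $\psi_i(\xi)$ be the $(\xi-\frac12)/N$ quantile of $\mu_i$, rounded to a multiple of $1/N$ in $[-1,1]$. Let $\bar\mu$ be the law of $(\psi_i(\xi_i))_i$ for uniform $\xi\in[N]^n$.

The quantile coupling of $x\sim\mu$ and $\bar x\sim\bar\mu$ has $E|x_i-\bar x_i|\le3/N$. For an integral polytope, each $s_j(x)$ has density at most $1/\alpha$. So, except with probability $3\beta$,
$$|s_j(x)|\ge\zeta\quad\text{and}\quad|s_j(x)-s_j(\bar x)|\le\zeta/2\qquad\text{for all }j.\tag{13}$$
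In particular, $|\mu(K)-\bar\mu(K)|\le3\beta$.

Let $\operatorname{tail}_w(v)$ be the Euclidean norm of $v$ after its $w$ largest coordinates in absolute value are deleted. Define
$$\rho(j,S)=\min_{v\in a_j+V_S}\operatorname{tail}_w(v).$$
A *chain at $x$* is a sequence $j_1,\dots,j_\ell$ such that
$$s_{j_t}(x)\le\eta\,\rho_t\quad\text{for all }t,\qquad\text{where }\rho_t=\rho(j_t,\{j_1,\dots,j_{t-1}\}).$$

**Lemma 7.** There are $\ell,\,1/\eta,\,w_0\le\operatorname{poly}$ such that, for every integer $w\ge w_0$ and every integral $K$,
$$\bar\mu\{x\in K:\text{there is a chain at }x\}\le6\beta .$$

*Proof.* Take $q,\varepsilon$ from Lemma 6, and put
$$\sigma=\frac{\alpha}{\sqrt{8\log(2n/\beta)}},\qquad p_0=\alpha\sigma,\qquad\eta=\frac{\varepsilon\sigma\sqrt{p_0/2}}8,\qquad d_0=\zeta\sqrt{p_0/2}.$$
Let $\ell$ be the least integer exceeding $q\log_2(4M\sqrt n/d_0)$.

By (13), it suffices to bound by $3\beta$ the $\mu$-probability that $x\in K$ and some sequence satisfies
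$$\zeta\le s_{j_t}(x)\le2\eta\rho_t\qquad(t\le\ell).\tag{14}$$

*The Gaussian component.* Consider the interval of length $\alpha$ on which $\mu_i$ has density at least $\alpha$. A normal law of variance $\sigma^2$ centered at its midpoint puts mass at most $\beta/n$ outside it. Conditioned on the interval, this law has density at most $1/\sigma$, so $\mu_i$ dominates $p_0$ times the conditioned law.

Up to total variation error $\beta$, we may therefore write $x=z+\sigma g_U$. Here $U$ contains each coordinate independently with probability $p_0$, the subscript denotes restriction to $U$, and $g$ is independent of $(U,z)$.

*The set $U$ detects all tails.* Consider the sets $H_\theta(v)=\{i:|v_i|>\theta\}$ with $v\in V_S$, $|S|\le\ell$ and $\theta\ge0$. For fixed $S$, they are determined by which of $2n$ linear forms on $V_S\times\mathbb R$ are positive. So there are at most $(m+1)^\ell(2n+1)^{\ell+1}$ such sets.

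Take $w_0=Cp_0^{-1}\ell\log(nm/\beta)$. By Chernoff's bound, except with probability $\beta$, each such set $H$ with $|H|>w_0$ satisfies $|H\cap U|\ge p_0|H|/2$. Then, for all these $v$,
$$|v_U|^2\ge\frac{p_0}2\int_0^\infty2\theta\,(|H_\theta(v)|-w)_+\,d\theta=\frac{p_0}2\operatorname{tail}_w(v)^2.\tag{15}$$

*A volume comparison.* Fix such a $U$, and fix $z$. Apply Lemma 6 in the variable $g_U$, in which the normals are $\sigma(a_j)_U$. Except with probability $\beta$, if $x\in K$ then there is a subspace $V\subset\mathbb R^U$ with $\dim V\le q$ and
$$s_j(x)\ge\varepsilon\sigma\operatorname{dist}((a_j)_U,V)\quad\text{for all }j.$$

Suppose that (14) also holds. Let $v_t=(a_{j_t})_U$, and let $d_t$ be its distance from the span of $v_1,\dots,v_{t-1}$. By (14) and (15),
$$d_t\ge\sqrt{p_0/2}\,\rho_t\ge d_0,\qquad\operatorname{dist}(v_t,V)\le\frac{2\eta\rho_t}{\varepsilon\sigma}\le\frac{d_t}4 .$$
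Split each $v_t$ into its components in $V$ and $V^\perp$, and expand the exterior product. Terms with more than $q$ components in $V$ vanish, so
$$\prod_td_t=|v_1\wedge\dots\wedge v_\ell|\le\sum_{J\subset[\ell],\,|J|\le q}(M\sqrt n)^{|J|}\prod_{t\notin J}\frac{d_t}4 .$$
This implies $1\le2^{-\ell}(4M\sqrt n/d_0)^q$, contradicting the choice of $\ell$. ∎

### 5.3. One restriction step

We use two further published results.

* Nisan [N]: read-once branching programs of width $W$ on $n'$ bits, read in a fixed order, are $\epsilon$-fooled by an explicit generator with seed length $O(\log n'\log(n'W/\epsilon))$.
* Bazzi [B]: a CNF $f$ with $s$ clauses has polynomials $f^-\le f\le f^+$ of degree $O(\log^2(s/\epsilon))$ with $E(f^+-f^-)\le\epsilon$ under the uniform distribution.

Together they imply the following.

$(*)$ *Nisan's generator with seed length poly fools, with error $2^{-\operatorname{poly}}$, the product of any program $B$ of width $2^{\operatorname{poly}}$ and any CNF $f$ of size $2^{\operatorname{poly}}$ on $n\log_2N$ bits.*

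Indeed, $Bf^-\le Bf\le Bf^+$. The polynomials $f^\pm$ have $2^{\operatorname{poly}}$ Fourier coefficients, each bounded in absolute value by $E|f^\pm|\le2$. The product of $B$ with a parity character is a difference of two programs of twice the width. So it suffices to run Nisan's generator with a small enough error $2^{-\operatorname{poly}}$.

Let $D=2\lceil2\ell\log(m/\beta)\rceil$ and $w=\lceil w_0+CD^2/\eta^2\rceil$. Let $p$ be the largest power of $1/2$ not exceeding $\eta^2/(CD)$. Sample the following independently, using poly random bits.

* A set $T\subset[n]$ whose membership indicators are $D$-wise independent with mean $p$.
* A string $\xi\in[N]^n$ that is the bitwise XOR of Nisan's output and an independent string of $D$-wise independent uniform symbols.

The string $\xi$ is $D$-wise independent. It also satisfies $(*)$, since the tests there are closed under bit flips. Define the *hybrid* $x'$ by setting $x'_i=\psi_i(\xi_i)$ for $i\in T$ and drawing the other coordinates independently from $\bar\mu$.

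**Lemma 8.** For every integral $K$, we have $P(x'\in K)\ge\bar\mu(K)-9\beta$.

*Proof.* For each $j$ and each $S$ with $|S|\le\ell$, take a minimizer in the definition of $\rho(j,S)$ and split off its $2w$ largest coordinates. This gives
$$a_j=f+h+v,$$
where $f\in V_S$, $h$ has at most $2w$ nonzero coordinates, $|v|\le\rho(j,S)$, and $\|v\|_\infty\le\rho(j,S)/\sqrt w$. Let $e_i$ be the mean of $\bar\mu_i$, and define the estimated slack
$$\hat s_{j,S}(x)=s_j(x)+\sum_{i\in T}v_i(x_i-e_i).$$
Given $T$ and the coordinates outside $T$, this estimate depends only on the values $(\langle a_l,x\rangle)_{l\in S}$ and on at most $2w$ coordinates of $x$.

*The estimates are accurate.* Let $x$ be either the hybrid or a sample from $\bar\mu$ independent of $T$. The error $\hat s_{j,S}-s_j$ is a sum of $D$-wise independent centered terms. Their total variance is at most $p\rho(j,S)^2$, and each is bounded by $2\rho(j,S)/\sqrt w$. Bernstein's moment inequality bounds the $L^D$ norm of the error by
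$$C\rho(j,S)\big(\sqrt{pD}+D/\sqrt w\big)\le\eta\rho(j,S)/(2e).$$
By Markov's inequality and a union bound, except with probability $m(m+1)^\ell e^{-D}\le\beta$,
$$|\hat s_{j,S}(x)-s_j(x)|\le\eta\rho(j,S)/2\qquad\text{for all }j\text{ and }|S|\le\ell.\tag{16}$$

*A membership test.* Start with $S=\emptyset$ and repeat the following step. If $\hat s_{j,S}>\eta\rho(j,S)/2$ for all $j$, accept. Otherwise add the first failing index to $S$. Reject after $\ell$ steps without acceptance.

Under (16), acceptance implies $x\in K$, and rejection produces a chain at $x$. By Lemma 7, a sample from $\bar\mu$ is therefore accepted with probability at least $\bar\mu(K)-7\beta$.

*The test is fooled.* Fix $T$ and the coordinates outside $T$. A *transcript* lists the indices $j$ chosen by the test, together with the values $\sum_{i\in T}a_{ji}x_i$. Each value has at most $3nMN$ possibilities, so there are $2^{\operatorname{poly}}$ transcripts.

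For a fixed accepting transcript, a read-once program of width $N(3nMN)^\ell$ checks the listed values. Once those values are substituted, the decisions of the test form a conjunction of at most $m\ell$ conditions, each on at most $2w$ symbols. This is a CNF with at most $m\ell N^{2w}=2^{\operatorname{poly}}$ clauses.

Distinct transcripts describe disjoint events. Summing $(*)$ over them, the acceptance probabilities of the hybrid and of a sample from $\bar\mu$ differ by at most $\beta$. Applying (16) to the hybrid now gives the lemma. ∎

### 5.4. Iteration

Run $\lceil p^{-1}\log(n/\beta)\rceil$ independent rounds. Each coordinate takes its value from the first round whose set $T$ contains it. With probability at least $1-\beta$ every coordinate is assigned. Set any unassigned coordinate to $0$, and call the result $X$. The seed length is poly.

Fixing coordinates of an integral polytope leaves an integral polytope. We can therefore apply Lemma 8 in each round to the unassigned coordinates, conditionally on the earlier rounds. This gives
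$$P(X\in K)\ge\bar\mu(K)-\beta\cdot\operatorname{poly}$$
for every integral $K$.

On the finite grid supporting $X$ and $\bar\mu$, the complement of $K$ is a disjoint union of $m$ integral $m$-polytopes, classified by the first violated constraint. Applying the lower bound to these as well gives
$$|P(X\in K)-\mu(K)|\le m\beta\cdot\operatorname{poly}.$$
Choose $\beta=(\alpha\delta/(nm))^{C}$ with $C$ large enough. The error is then at most $\delta/2$, and the seed length is $\operatorname{poly}(\log(nm/\delta)/\alpha)$. This proves Theorem 2. ∎

## References

[AW] M. Ajtai, A. Wigderson. Deterministic simulation of probabilistic constant depth circuits. FOCS 1985.

[B] L. Bazzi. Polylogarithmic independence can fool DNF formulas. *SIAM J. Comput.* 38 (2009).

[CCKK22] V. Chernozhukov, D. Chetverikov, K. Kato, Y. Koike. Improved central limit theorem and bootstrap approximations in high dimensions. *Ann. Statist.* 50 (2022).

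[CCKK26] V. Chernozhukov, D. Chetverikov, K. Kato, Y. Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474.

[CDS] E. Chattopadhyay, A. De, R. Servedio. Simple and efficient pseudorandom generators from Gaussian processes. CCC 2019.

[FK] X. Fang, Y. Koike. High-dimensional central limit theorems by Stein's method. *Ann. Appl. Probab.* 31 (2021).

[FKLZ] X. Fang, Y. Koike, S.-H. Liu, Y.-K. Zhao. High-dimensional central limit theorems by Stein's method in the degenerate case. arXiv:2305.17365.

[GOWZ] P. Gopalan, R. O'Donnell, Y. Wu, D. Zuckerman. Fooling functions of halfspaces under product distributions. CCC 2010.

[HKM] P. Harsha, A. Klivans, R. Meka. An invariance principle for polytopes. *J. ACM* 59 (2012).

[K] D. Kane. A pseudorandom generator for polynomial threshold functions of Gaussian with subpolynomial seed length. CCC 2014.

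[KMN] D. Kane, R. Meka, J. Nelson. Almost optimal explicit Johnson–Lindenstrauss families. RANDOM 2011.

[LM] M. Lopes, R. Masini. High-dimensional Gaussian and bootstrap approximation: near $1/\sqrt n$ rates with general covariance. arXiv:2611.17923.

[MW] M. Meyer, M. Woodroofe. On the degrees of freedom in shape-restricted regression. *Ann. Statist.* 28 (2000).

[N] N. Nisan. Pseudorandom generators for space-bounded computation. *Combinatorica* 12 (1992).

[OST] R. O'Donnell, R. Servedio, L.-Y. Tan. Fooling polytopes. *J. ACM* 69 (2022).

[QYZZ] M. Qin, P. Yao, M. Zhao, H. Zhou. Fooling thresholds of halfspaces. arXiv:2609.21329.

[T] M. Talagrand. Transportation cost for Gaussian and other product measures. *Geom. Funct. Anal.* 6 (1996).
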